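\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\aC}{\mathcal{C}}
\newcommand{\aD}{\mathcal{D}}
\newcommand{\aE}{\mathcal{E}}
\newcommand{\aF}{\mathcal{F}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\aT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lay}{\mathrm{Sp}^{\omega}_{K(n)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{hsp}{Hovey--Strickland Problem}
\newtheorem*{main-l}{Layer Theorem}
\newtheorem*{main-d}{Periodic D\'evissage Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

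\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@thm\makeatother

\begin{document}

\title[The $K$-theory of the chromatic layers]
{Periodic d\'evissage and the algebraic $K$-theory of the chromatic layers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the problem of Hovey and Strickland on the Grothendieck group of
compact $K(n)$-local spectra at every height $n$ and every prime with
$2p-2>n^{2}+n$: the group is $\bZ$. We also compute all the higher $K$-groups
of this category up to $p$-primary torsion, and show that the torsion vanishes
through degree $2p-2-n^{2}-n$. These results come from a d\'evissage theorem
for stable categories that have a periodic substitute for the heart of a
bounded $t$-structure.
\end{abstract}

\maketitle

\section*{Introduction}

Algebraic $K$-theory turns localizations of stable categories into cofiber
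sequences of spectra. Waldhausen proposed using this to study the $K$-theory
of the $p$-local sphere one chromatic height at a time \cite{Wal84}. Writing
$L_{n}$ for localization at the Johnson--Wilson theory $E(n)$, the difference
between $K(L_{n}S)$ and $K(L_{n-1}S)$ is measured by the $K$-theory of the
category $\Lay$ of compact $K(n)$-local spectra, the $n$-th \emph{layer} of
the tower.

For a regular local ring, Quillen's d\'evissage theorem expresses the
corresponding layers in terms of residue fields \cite{Qui73}. Blumberg and
Mandell brought d\'evissage to ring spectra by showing that finite Postnikov
towers of modules have the same $K$-theory as their homotopy groups
\cite{BM08}. This gave them the cofiber sequence $K(\bZ)\to K(ku)\to K(KU)$,
and Barwick later extended their theorem to all bounded $t$-structures
\cite{Bar15}. The layers lie outside the reach of these results. Every object
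of $\Lay$ is equivalent to a positive suspension of itself, so there is no
bounded $t$-structure, and even $K_{0}$ is not evident. It appears among the
problems at the end of \cite{HS99}.

\begin{hsp}
Determine the Grothendieck group $K_{0}(\Lay)$.
\end{hsp}

There is one visible invariant. If $X$ is compact in the $K(n)$-local
category, then $E(n)_{*}X$ has finite length as a graded module, and
\[
\len X=\length E(n)_{\mathrm{even}}X-\length E(n)_{\mathrm{odd}}X
\]
defines a homomorphism $K_{0}(\Lay)\to\bZ$. Levy solved the problem for $n=1$
in the course of describing $K(L_{K(1)}S)$ in terms of topological cyclic
homology \cite{Levy}. We know of no solution at any greater height. In this
paper we give one at all heights, for all but finitely many primes at each
height, and we treat the higher $K$-groups at the same time.

\begin{main-l}
Let $n\geq1$, let $p$ be a prime with $2p-2>n^{2}+n$, and put
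$r=2p-2-n^{2}-n$. Then $\len\colon K_{0}(\Lay)\to\bZ$ is an isomorphism. For
every $j\geq0$,
\[
K_{j}(\Lay)\cong K_{j}(\bF_{p})\oplus K_{j-1}(\bF_{p})\oplus P_{j},
\]
where $P_{j}$ is a $p$-primary torsion group that vanishes for $j\leq r$.
Moreover, there are isomorphisms
\[
K_{j}(L_{n}S)\cong K_{j}(\bZ_{(p)})\oplus K_{j-1}(\bF_{p})
\]
for $j\leq r$, and for all $j$ after inverting $p$.
\end{main-l}

In the same range, and away from $p$, the theorem of Blumberg and Mandell
gives these same groups $K_{j}(\bF_{p})\oplus K_{j-1}(\bF_{p})$ for the Morava
$K$-theory spectrum $K(n)$. To that extent the layer has the $K$-theory of its
residue field. The restriction on the degree cannot be removed, since Levy's
computation shows that infinitely generated $p$-torsion occurs in the
$K$-theory of $L_{1}S$.

The Layer Theorem follows from a general statement. At large primes, the
spectra whose $E(n)$-homology lies in degrees divisible by $q=2p-2$ behave
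much like the heart of a $t$-structure, except that they are preserved by
$\Sigma^{q}$. We axiomatize this in Definition~\ref{defheart} as a
\emph{periodic heart} $\aE$ of period $q$ and dimension $d$. Its homotopy
category $\aA$ is abelian, and both $\aE$ and $\aA$ carry the automorphism
$\sigma=\Sigma^{q}$.

\begin{main-d}
Let $\aC$ be a small stable $\infty$-category with a periodic heart $\aE$ of
period $q$ and dimension $d$. There is a cofiber sequence
\[
K(\aA)\to K(\aE)\to K(\aC).
\]
For $j\leq q-d$ it yields short exact sequences
\[
0\to K_{j}(\aA)/(1-\sigma)\to K_{j}(\aC)\to K_{j-1}(\aA)^{\sigma}\to0.
\]
If all groups of maps in the homotopy category of $\aC$ are $p$-primary
torsion, then these sequences exist for all $j$ after inverting $p$.
\end{main-d}

The proof manufactures a category $\aD$ that stands to $\aC$ as $ku$ stands to
$KU$. The objects of $\aD$ killed by its Bott element are finite Postnikov
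towers, and the idea of \cite{BM08} identifies their $K$-theory with $K(\aA)$.

Several other ingredients are borrowed. The use of sparseness to make
$E(n)$-local spectra algebraic is due to Bousfield \cite{Bou85} and Franke
\cite{Fra96}, and was developed further in \cite{Pst21,PP}. Our bound on $p$
is the one under which Hovey and Sadofsky computed the Picard group
\cite{HSad}. The category $\aD$ is a form of Pstr\k{a}gowski's synthetic
spectra \cite{Pst23}, and the estimate in Theorem~\ref{thmconn} is of the kind
used by Raptis \cite{Rap22}. Levy and Sosnilo have extended trace methods to
categories of finite cohomological dimension \cite{LS}; we use no trace
methods. We also recall an announcement by Levy of joint work with Burklund on
the $K$-theory of finite type $n$ spectra with $p$ inverted. We have not seen
that work, and our statements with $p$ inverted should be regarded as close
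to it.

We do not solve the problem at the primes with $2p-2\leq n^{2}+n$. The last
section shows that some inequality between period and dimension is needed: for
compact $K(3)$-local modules over Lubin--Tate theory, the Grothendieck group
is infinitely generated at every prime.

\section{The Main Argument}\label{secmain}

This section derives both theorems of the introduction from five statements
whose proofs occupy Sections~\ref{seccover}--\ref{secpure}. We work with
$\infty$-categories. We write $\hom(X,Y)$ for the mapping spectrum in a stable
category and $[X,Y]$ for its $\pi_{0}$. The stable subcategory
\emph{generated} by a collection of objects is its closure under finite limits
and colimits; no retracts are added. Outside Section~\ref{secexample},
$K$ denotes connective $K$-theory, and $K_{-1}$ is read as zero.

\begin{defn}\label{defheart}
Let $d\geq0$, and let $q\geq d+2$ be even. A \emph{periodic heart} of period
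$q$ and dimension $d$ in a small stable category $\aC$ is a full subcategory
$\aE$ with the following properties.
\begin{enumerate}
\item $\aE$ contains $0$, is closed under extensions and under
$\Sigma^{\pm q}$, and generates $\aC$.
\item $[X,\Sigma^{s}Y]=0$ for $X,Y$ in $\aE$ and $d<s<q$.
\item The homotopy category $\aA$ of $\aE$ is abelian. Cofiber sequences with
all three terms in $\aE$ are short exact in $\aA$, and the cofiber of a
monomorphism of $\aA$ lies in $\aE$.
\item For $X,Y$ in $\aE$ and $0<s\leq d$, every map $X\to\Sigma^{s}Y$ becomes
zero on composing with some epimorphism $X'\to X$ of $\aA$.
\end{enumerate}
\end{defn}

We regard $\aE$ as an exact $\infty$-category whose exact sequences are the
cofiber sequences with terms in $\aE$. By (3), every monomorphism and every
epimorphism of $\aA$ occurs in such a sequence. By (1) and (2), for $X,Y$ in
$\aE$ we have
\begin{equation}\label{eqgap}
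\pi_{-d-1}\hom(X,Y)=0,\qquad \pi_{j}\hom(X,Y)=0\quad\text{for }0<j<q-d.
\end{equation}

Let $\nu\colon\aE\to\aD$ be the stable hull of $\aE$, that is, the initial
exact functor from $\aE$ to a stable category \cite{Kle22}. Saunier and Winges
show that for any exact $\infty$-category this functor induces an equivalence
on connective $K$-theory \cite{SW}, so $K(\aE)\simeq K(\aD)$. The inclusion of
$\aE$ extends to an exact functor $\rho\colon\aD\to\aC$. Our first result,
proved in Section~\ref{seccover}, says that $\rho$ inverts a Bott element.

\begin{thm}\label{thmloc}
There is a cofiber sequence of exact functors $\aE\to\aD$,
\[
\Sigma^{q}\nu\sigma^{-1}\xrightarrow{\ \beta\ }\nu\longrightarrow h,
\]
such that $\rho$ induces an equivalence $\aD/\aT\simeq\aC$, where $\aT$ is the
stable subcategory generated by the objects $hX$.
\end{thm}

The next two results are proved in Section~\ref{sectstr}.

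\begin{thm}\label{thmtstr}
The category $\aT$ has a bounded $t$-structure, and $h$ induces an equivalence
from $\aA$ to its heart.
\end{thm}

\begin{thm}\label{thmconn}
The map $K_{j}(\aE)\to K_{j}(\aA)$ is an isomorphism for $j\leq q-d$. If all
groups of maps in the homotopy category of $\aC$ are $p$-primary torsion, then
it is an isomorphism for all $j$ after inverting $p$.
\end{thm}

These three statements give the Periodic D\'evissage Theorem. A category with
a bounded $t$-structure is idempotent complete \cite{AGH}, so $\aT$ is thick
in $\aD$. Waldhausen's Fibration Theorem \cite[1.6.4]{Wal85} and
Theorem~\ref{thmloc} therefore give a cofiber sequence
$K(\aT)\to K(\aD)\to K(\aC)$. The d\'evissage theorem of \cite{BM08}, in the
form given by Barwick \cite{Bar15}, says that the inclusion of the heart of a
bounded $t$-structure is an equivalence on connective $K$-theory. So
$K(\aT)\simeq K(\aA)$ by Theorem~\ref{thmtstr}, and we have the asserted
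cofiber sequence. The composite
\[
K(\aE)\to K(\aA)\simeq K(\aT)\to K(\aD)\simeq K(\aE)
\]
is induced by $h$. Since $q$ is even, the Additivity Theorem shows that it is
$1-\sigma^{-1}$. In the degrees covered by Theorem~\ref{thmconn}, the long
exact sequence thus reads
\[
K_{j}(\aA)\xrightarrow{1-\sigma^{-1}}K_{j}(\aA)\to K_{j}(\aC)\to
K_{j-1}(\aA)\xrightarrow{1-\sigma^{-1}}K_{j-1}(\aA),
\]
which completes the proof. Note that the map out of $K_{j}(\aA)\cong
K_{j}(\aE)$ to $K_{j}(\aC)$ is induced by the inclusion $\aE\subset\aC$.

We turn to the Layer Theorem. Put $E=E(n)$, $q=2p-2$, and $d=n^{2}+n$, and
assume $q>d$. Both numbers are even, so $r=q-d\geq2$; also $p>n+1$. Let
$I_{k}=(p,v_{1},\dotsc,v_{k-1})\subset E_{*}$. For $1\leq k\leq n$, let
$\aC_{k}$ be the category of compact $E$-local spectra $X$ such that $E_{*}X$
is killed by a power of $I_{k}$. Then $\aC_{1}$ consists of the rationally
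trivial compact objects, and $\aC_{n}\simeq\Lay$ \cite[\S\S6,8]{HS99}. In each
$\aC_{k}$, all groups of maps are $p$-primary torsion.

Call an $E_{*}E$-comodule \emph{pure} if it is concentrated in degrees
divisible by $q$, and call an $E$-local spectrum pure if its $E$-homology is.
Let $\aE_{k}$ consist of the pure objects of $\aC_{k}$. Let $\aA_{k}$ be the
abelian category of pure comodules that are finitely generated over $E_{*}$
and killed by a power of $I_{k}$. We prove the following two results in
Section~\ref{secpure}.

\begin{thm}\label{thmpure}
The subcategory $\aE_{k}$ is a periodic heart in $\aC_{k}$ of period $q$ and
dimension $d$, and $E_{*}$ identifies its homotopy category with $\aA_{k}$.
\end{thm}

\begin{thm}\label{thmcomod}
Let $a_{i}=(p^{i}-1)/(p-1)$ and $f_{k}=\prod_{i=k}^{n}(1-\sigma^{a_{i}})$. The
exact functors $V\mapsto V\otimes_{\bF_{p}}\sigma^{i}E_{*}/I_{k}$, for
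$i\in\bZ$, induce isomorphisms
\[
K_{j}(\bF_{p})[\sigma^{\pm1}]/f_{k}\cong K_{j}(\aA_{k}).
\]
\end{thm}

Until the end of this section, assertions about $K_{j}$ are to be read in two
ways: integrally when $j\leq r$, and with $p$ inverted for arbitrary $j$.

Write $f_{k}=(1-\sigma)g$. The polynomials $1-\sigma$ and $g$ have leading
coefficient $\pm1$, so they act injectively on
$K_{j}(\bF_{p})[\sigma^{\pm1}]$. It follows that the kernel and the cokernel
of $1-\sigma$ on $K_{j}(\aA_{k})$ are both isomorphic to $K_{j}(\bF_{p})$. The
Periodic D\'evissage Theorem then gives exact sequences
\begin{equation}\label{eqses}
0\to K_{j}(\bF_{p})\to K_{j}(\aC_{k})\to K_{j-1}(\bF_{p})\to0.
\end{equation}
By Quillen's computation, $K_{j}(\bF_{p})$ is zero for even $j>0$ and is
finite of order prime to $p$ for odd $j$. So \eqref{eqses} splits: for $j=1$
the quotient is free, and otherwise one of the two ends vanishes.

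Take $k=n$. The group $K_{0}(\aC_{n})\cong\bZ$ is generated by the pure
spectrum with homology $E_{*}/I_{n}$, on which $\len$ takes the value $1$.
Hence $\len$ is an isomorphism. For $j\geq2$ the group $K_{j}(\aC_{n})[1/p]$
is finite, so $K_{j}(\aC_{n})$ is a torsion group, and it is the sum of
$K_{j}(\aC_{n})[1/p]$ and its $p$-primary part $P_{j}$. Together with the
integral statement for $j\leq r$, this proves the part of the Layer Theorem
that concerns $\Lay$.

For $L_{n}S$ we use a standard fact about a map of connective ring spectra
that is an isomorphism on $\pi_{0}$. If the map is $c$-connected with
$c\geq1$, then it induces a $(c+1)$-connected map on $K$-theory
\cite[1.1]{Wal78}. If the homotopy groups of its fiber are $p$-primary
torsion, then it induces an equivalence on $K$-theory with $p$ inverted. Both
statements come from the plus construction.

Let $\aF$ be the category of rationally trivial finite $p$-local spectra. The
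localization sequence
\[
K(\aF)\to K(S_{(p)})\to K(\bQ)
\]
maps to each of the localization sequences
\[
K(\bF_{p})\to K(\bZ_{(p)})\to K(\bQ),\qquad
K(\aC_{1})\to K(L_{n}S)\to K(\bQ).
\]
The map $S_{(p)}\to\bZ_{(p)}$ is $(2p-3)$-connected and $r\leq2p-4$. Therefore
$K_{j}(S_{(p)})\cong K_{j}(\bZ_{(p)})$ and $K_{j}(\aF)\cong K_{j}(\bF_{p})$.

Now let $B=\tau_{\geq0}\End(S/p)$, whose $K$-theory is that of the additive
category of finite wedges of Moore spectra $S/p$. Since $p$ is odd,
$\pi_{0}B=\bF_{p}$, and $B\to\bF_{p}$ is $(2p-4)$-connected. The composite
$K_{j}(B)\to K_{j}(\aF)\to K_{j}(\bF_{p})$ is the map induced by
$B\to\bF_{p}$, so both of its factors are isomorphisms. The spectrum
$L_{n}S/p$ is pure, with homology $E_{*}/I_{1}$. It follows that
$K_{j}(\aF)\to K_{j}(\aC_{1})$ is the injection in \eqref{eqses} for $k=1$.

The boundary map $K_{j+1}(\bQ)\to K_{j}(\aC_{1})$ is therefore the classical
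boundary map to $K_{j}(\bF_{p})$ followed by this injection. By Gersten's
theorem for discrete valuation rings with finite residue field \cite{Ger73},
the classical boundary map is surjective with kernel $K_{j+1}(\bZ_{(p)})$. We
obtain exact sequences
\[
0\to K_{j-1}(\bF_{p})\to K_{j}(L_{n}S)\to K_{j}(\bZ_{(p)})\to0,
\]
and $K_{j}(S_{(p)})\to K_{j}(L_{n}S)$ splits them. This finishes the proof of
the Layer Theorem.

\section{The Stable Hull and the Proof of Theorem~\ref{thmloc}}
\label{seccover}

To compute mapping spectra in $\aD$ we use its description by presheaves. Let
$\aP_{0}$ be the category of functors from $\aE^{\mathrm{op}}$ to spectra that
preserve finite products. It is compactly generated by the objects
$yX=\tau_{\geq0}\hom(-,X)$, and $\hom(yX,F)\simeq F(X)$. The functors with
homotopy concentrated in degree zero are the additive presheaves of abelian
groups on $\aA$.

For an exact sequence $e=(A\to B\to C)$ in $\aE$, let $t(e)$ be the total
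cofiber of $yA\to yB\to yC$. The long exact sequence of homotopy groups shows
that $t(e)$ is concentrated in degree zero, where it is the cokernel of
$[-,B]\to[-,C]$. Let $\aP\subset\aP_{0}$ consist of the functors $F$ with
$\hom(t(e),F)=0$ for all $e$. These are the functors that take exact sequences
to fiber sequences, and they are closed under pointwise colimits. Let
$L\colon\aP_{0}\to\aP$ be the left adjoint of the inclusion. Then $\nu=Ly$,
the stable hull $\aD$ is the stable subcategory of $\aP$ generated by the
objects $\nu X$, and $\aP\simeq\Ind\aD$ \cite{Kle22}. In particular
\begin{equation}\label{eqyoneda}
\hom(\nu X,F)\simeq F(X)\qquad\text{for }F\text{ in }\aP.
\end{equation}

Call an additive presheaf $M$ on $\aA$ \emph{effaceable} if every element of
every group $M(C)$ is killed by some epimorphism $B\to C$.

\begin{lem}\label{lemeff}
If $M$ is effaceable, then $LM=0$.
\end{lem}

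\begin{proof}
Each $t(e)$ is effaceable, because epimorphisms are stable under pullback.
Sums and subobjects of effaceable presheaves are effaceable. An element of
$M(C)$ killed by the epimorphism in $e$ determines a map $t(e)\to M$ whose
image contains it. So $M$ is a quotient of a sum of presheaves $t(e)$, and the
kernel is again effaceable. Repeating this gives cofiber sequences
$M_{i+1}\to Q_{i}\to M_{i}$ with $M_{0}=M$, with $LQ_{i}=0$, and with each
$M_{i}$ concentrated in degree zero. The functor $L$ inverts every map in the
sequence
\[
M\to\Sigma M_{1}\to\Sigma^{2}M_{2}\to\dotsb.
\]
The colimit of this sequence is zero and $L$ preserves colimits, so $LM=0$.
\end{proof}

\begin{prop}\label{propnu}
There is a natural equivalence $\nu Y\simeq\tau_{\geq-d}\hom(-,Y)$.
\end{prop}

\begin{proof}
The functor $\tau_{\geq-d}$ preserves a fiber sequence of spectra whenever
$\pi_{-d-1}$ of the fiber vanishes. By \eqref{eqgap}, it follows that
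$\tau_{\geq-d}\hom(-,Y)$ lies in $\aP$. The cofiber of
$yY\to\tau_{\geq-d}\hom(-,Y)$ has a finite Postnikov tower, with layers the
presheaves $[-,\Sigma^{s}Y]$ for $0<s\leq d$. These are effaceable by
Definition~\ref{defheart}(4), so $L$ kills the cofiber.
\end{proof}

Write $\overline{Y}=\hom(-,Y)$, an object of $\aP$. Since
$\sigma=\Sigma^{q}$, the proposition gives
\begin{equation}\label{eqshift}
\Sigma^{iq}\nu\sigma^{-i}Y\simeq\tau_{\geq iq-d}\overline{Y}
\qquad\text{for all }i\in\bZ.
\end{equation}
Define $\beta$ to be the map
$\tau_{\geq q-d}\overline{Y}\to\tau_{\geq-d}\overline{Y}$, and let $hY$ be its
cofiber. As a cofiber of exact functors, $h$ is exact. By \eqref{eqgap},
\begin{equation}\label{eqh}
hY\simeq\tau_{\leq0}\tau_{\geq-d}\overline{Y}.
\end{equation}
Thus the objects of $\aT$ have finite Postnikov towers.

\begin{proof}[Proof of Theorem~\ref{thmloc}]
The functor $\rho$ extends to a colimit-preserving functor
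$\aP\to\Ind\aC$. By \eqref{eqyoneda}, its right adjoint sends $Y$ to
$\overline{Y}$. The unit $\nu Y\to\overline{Y}$ extends the map
$yY\to\overline{Y}$, so it is the natural map out of the truncation. Under
\eqref{eqshift}, the composite of $\beta$ with this unit is the $q$-fold
suspension of the unit for $\sigma^{-1}Y$. The adjoint of that composite is
$\rho\beta$, so $\rho\beta$ is an equivalence. Hence $\rho$ vanishes on $\aT$,
and $\hom(F,\overline{Y})=0$ for every $F$ in $\aT$.

On the other hand, $\overline{Y}$ is the colimit of the objects
\eqref{eqshift} as $i\to-\infty$, and the successive cofibers are shifts of
objects $h\sigma^{-i}Y$. So the cofiber of $\nu Y\to\overline{Y}$ lies in
$\Ind\aT$. These two facts say that $\overline{Y}$ is the localization of
$\nu Y$ away from $\aT$. Therefore
\[
\hom_{\aD/\aT}(\nu X,\nu Y)\simeq\hom(\nu X,\overline{Y})\simeq
\hom_{\aC}(X,Y).
\]
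The objects $\nu X$ generate $\aD$, so $\aD/\aT\to\aC$ is fully faithful. Its
image is a stable subcategory containing $\aE$, which is all of $\aC$ by
Definition~\ref{defheart}(1).
\end{proof}

\section{The Proof of Theorems~\ref{thmtstr} and~\ref{thmconn}}
\label{sectstr}

Both proofs use the gap \eqref{eqgap} to replace mapping spectra by groups of
maps in $\aA$.

\begin{proof}[Proof of Theorem~\ref{thmtstr}]
For $X,Y$ in $\aE$, the definition of $h$ and \eqref{eqyoneda} give a fiber
sequence
\[
\hom(hX,hY)\to(hY)(X)\to\Sigma^{-q}(hY)(\sigma^{-1}X).
\]
By \eqref{eqh}, the last term has homotopy only in degrees $\leq-q\leq-2$. So
the first map is an isomorphism on $\pi_{j}$ for $j\geq-1$. We conclude that
$[\Sigma^{j}hX,hY]=0$ for $j>0$, and that
\[
[hX,hY]\cong[X,Y],\qquad [hX,\Sigma hY]\cong[X,\Sigma Y].
\]
The first isomorphism is inverse to the map induced by $h$. Hence $h$ embeds
$\aA$ as a full subcategory of the homotopy category of $\aT$, with no maps to
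negative shifts. Since $h$ is exact, it takes short exact sequences to
distinguished triangles. In the terminology of \cite[1.2]{BBD}, the image of
$h$ is an admissible abelian subcategory.

The image is also closed under extensions. Given $w\colon X\to\Sigma Y$, form
the corresponding exact sequence $Y\to B\to X$ in $\aE$. The cofiber sequence
$hY\to hB\to hX$ is a truncation of
$\overline{Y}\to\overline{B}\to\overline{X}$, so its connecting map
corresponds to $w$ under the second isomorphism above. Thus every extension of
$hX$ by $hY$ has the form $hB$.

An admissible abelian subcategory that is closed under extensions is the heart
of a bounded $t$-structure on the triangulated subcategory that it generates
\cite[1.3.13--14]{BBD}. In our case this subcategory is the homotopy category
of $\aT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmconn}]
The $K$-theory space of $\aE$ is $\Omega|(S_{\bullet}\aE)^{\simeq}|$, and
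similarly for $\aA$. For $m\geq1$, the category $S_{m}\aE$ is equivalent to
the category of sequences $X_{1}\to\dotsb\to X_{m}$ in $\aE$ whose maps are
monomorphisms in $\aA$. Every sequence of monomorphisms in $\aA$ lifts to such
a sequence. For two sequences $X$ and $Y$, the mapping spectrum of diagrams in
$\aC$ sits in a fiber sequence
\[
\hom(X,Y)\to\prod_{i}\hom(X_{i},Y_{i})\to\prod_{i}\hom(X_{i},Y_{i+1}).
\]
The last term has $\pi_{1}=0$ by \eqref{eqgap}, as $q-d\geq2$. It follows that
$[X,Y]$ is the group of maps in $S_{m}\aA$. So $S_{m}\aA$ is the homotopy
category of $S_{m}\aE$.

To control the higher homotopy groups, filter $X$ by the sequences that agree
with $X$ up to position $i$ and are constant from there on. The $i$-th
quotient is zero before position $i$ and is constant at $X_{i}/X_{i-1}$ from
position $i$ on, where $X_{0}=0$. Consequently $\hom(X,Y)$ is a finite
extension of the spectra $\hom(X_{i}/X_{i-1},Y_{i})$. By \eqref{eqgap},
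$\pi_{j}\hom(X,Y)=0$ for $0<j<q-d$.

It follows that the fibers of
$(S_{m}\aE)^{\simeq}\to(S_{m}\aA)^{\simeq}$ are $(q-d)$-connected. This map is
thus $(q-d+1)$-connected for every $m$, and it is an equivalence for $m=0$.
Its geometric realization is therefore $(q-d+2)$-connected \cite[2.4]{ERW}.
Taking loops proves the first assertion.

Under the torsion hypothesis, the same fibers are simply connected spaces with
$p$-primary torsion homotopy groups. The map is then an isomorphism on
homology with coefficients in $\bZ[1/p]$ for every $m$, and so it is one after
realization. The realizations are connected infinite loop spaces, and the
second assertion follows.
\end{proof}

\section{Pure Spectra and the Proof of Theorems~\ref{thmpure}
and~\ref{thmcomod}}\label{secpure}

We use three known facts about graded $E_{*}E$-comodules. ``Finitely
generated'' always means finitely generated over $E_{*}$.

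\begin{enumerate}
\item[(a)] Comodules form a Grothendieck abelian category, in which every
object is the union of its finitely generated subobjects \cite{Hov04}. A
finitely generated comodule has a finite filtration whose quotients are shifts
of the comodules $E_{*}/I_{i}$, $0\leq i\leq n$. The primitives of
$E_{*}/I_{i}$ are $\bF_{p}[v_{i}]$ for $0<i<n$ and $\bF_{p}[v_{n}^{\pm1}]$ for
$i=n$ \cite[\S5]{HS05}.
\item[(b)] For $p>n+1$, we have $\Ext^{s}(M,N)=0$ for all comodules $M,N$ and
all $s>d$ \cite{Fra96}, \cite[\S2]{Pst21}.
\item[(c)] Each injective comodule $J$ is the homology of an $E$-local
spectrum that represents the functor $\Hom(E_{*}(-),J)$. Injective resolutions
therefore give an Adams spectral sequence
\[
E_{2}^{s,t}=\Ext^{s}(E_{*}\Sigma^{t}X,E_{*}Y)\Longrightarrow[\Sigma^{t-s}X,Y]
\]
for $E$-local $Y$, natural in $X$ \cite{Fra96,PP}. It converges by (b).
\end{enumerate}

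Since $E_{*}E$ is concentrated in degrees divisible by $q$, every comodule is
the direct sum of its parts in the $q$ residue classes of degrees. If $X$ and
$Y$ are pure, then $E_{2}^{s,t}$ vanishes unless $q$ divides $t$ and
$0\leq s\leq d$. There is no room for differentials, and we get natural
isomorphisms
\begin{equation}\label{eqext}
[X,\Sigma^{s}Y]\cong\Ext^{s}(E_{*}X,E_{*}Y)\qquad\text{for }0\leq s<q.
\end{equation}

\begin{lem}\label{lemreal}
The functor $E_{*}$ is an equivalence from the homotopy category of pure
$E$-local spectra to the category of pure comodules. A pure spectrum is
compact if and only if its homology is finitely generated.
\end{lem}

\begin{proof}
The functor is fully faithful by \eqref{eqext}. We realize a pure comodule $M$
by induction on its injective dimension, starting from (c). Choose an exact
sequence $0\to M\to J\to M'\to0$ with $J$ pure and injective. Both $J$ and
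$M'$ are realized, and so is the map between them by \eqref{eqext}. The fiber
of that map realizes $M$.

Compact objects have finitely generated homology because $E_{*}$ is
Noetherian. Conversely, the cofiber of a map of pure spectra that is injective
on homology is pure and realizes the cokernel. Starting from $L_{n}S$ and
using the maps $v_{i}$, we see that the spectra realizing the comodules
$E_{*}/I_{i}$ are compact. By the filtration in (a), so is every pure spectrum
with finitely generated homology.
\end{proof}

Call a comodule \emph{torsion} if each of its elements is killed by a power of
$I_{k}$.

\begin{lem}\label{lemkill}
Let $M$ be in $\aA_{k}$, let $N$ be a torsion comodule, and let $s>0$. Every
class in $\Ext^{s}(M,N)$ is killed by some epimorphism $M'\to M$ in $\aA_{k}$.
\end{lem}

\begin{proof}
We first show that the injective hull of $N$ is torsion. Let $N'$ be a
finitely generated subcomodule of the hull. The ideal $I_{k}$ is invariant, so
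$I_{k}^{m}N'$ is a subcomodule. By the Artin--Rees lemma it meets $N\cap N'$
trivially for large $m$. The hull is an essential extension of $N$, so
$I_{k}^{m}N'=0$.

Hence $N$ has an injective resolution $J^{\bullet}$ by torsion comodules. The
given class is represented by a map from $M$ to the image of
$J^{s-1}\to J^{s}$. Pulling back $J^{s-1}$ along this map gives a torsion
comodule $M''$ and an epimorphism $M''\to M$ that kills the class. By (a),
there is a finitely generated pure subcomodule $M'\subset M''$ that still
surjects onto $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpure}]
Lemma~\ref{lemreal} identifies the homotopy category of $\aE_{k}$ with
$\aA_{k}$. The long exact sequence in homology gives
Definition~\ref{defheart}(3) and the closure properties in (1). Condition (2)
follows from \eqref{eqext} and (b), and condition (4) follows from
\eqref{eqext} and Lemma~\ref{lemkill}.

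It remains to show that $\aE_{k}$ generates $\aC_{k}$. Let $X$ be in
$\aC_{k}$, and let $M_{i}$ be the part of $E_{*}X$ in degrees congruent to $i$
modulo $q$. We claim that there is a map $\Sigma^{i}Q\to X$, with $Q$ in
$\aE_{k}$, whose image in homology is $M_{i}$. Begin with an object $Q$ such
that $E_{*}\Sigma^{i}Q\cong M_{i}$. The inclusion of $M_{i}$ is a class on the
zero line of the spectral sequence (c). If it supports a differential $d_{s}$,
then the target is represented by an element of an $\Ext^{s}$ group. By
Lemmas~\ref{lemkill} and~\ref{lemreal}, we can kill this element by composing
with a map $Q'\to Q$ in $\aE_{k}$ that is surjective on homology. The new
class has the same image $M_{i}$ and survives one page longer. After finitely
many steps we have a permanent cycle, which proves the claim.

The cofiber of $\Sigma^{i}Q\to X$ has no homology in the residue class $i$,
and its homology agrees with that of $X$ in all residue classes other than $i$
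and $i+1$. Carry out this construction for $i=0,1,\dotsc,q-2$ in turn. The
last cofiber has homology only in the residue class $q-1$, so it is a shift of
an object of $\aE_{k}$. Thus $X$ is a finite extension of shifts of objects of
$\aE_{k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcomod}]
Put $\aA_{n+1}=0$ and $f_{n+1}=1$. We first compute the $K$-theory of the
Serre quotient $\aA_{k}/\aA_{k+1}$. By (a), every nonzero subcomodule of
$E_{*}/I_{k}$ contains a nonzero primitive, and hence a power of $v_{k}$. So
$E_{*}/I_{k}$ becomes simple in the quotient. By the filtration in (a), every
object of the quotient has finite length, with composition factors of the form
$\sigma^{i}E_{*}/I_{k}$.

The comodule $E_{*}/I_{k}$ has no nonzero subobject in $\aA_{k+1}$, and the
subobjects $v_{k}^{m}E_{*}/I_{k}$ are cofinal among those with quotient in
$\aA_{k+1}$. The graded endomorphism ring of $E_{*}/I_{k}$ in the quotient is
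therefore $\bF_{p}[v_{k}^{\pm1}]$. As $|v_{k}|=qa_{k}$, the simple objects are
indexed by $i$ modulo $a_{k}$, and each has endomorphism ring $\bF_{p}$. Write
$R_{j}=K_{j}(\bF_{p})[\sigma^{\pm1}]$, and let
$\iota_{k}\colon R_{j}\to K_{j}(\aA_{k})$ be the map in the statement. By
Quillen's d\'evissage theorem, $\iota_{k}$ induces an isomorphism
\[
R_{j}/(1-\sigma^{a_{k}})\cong K_{j}(\aA_{k}/\aA_{k+1}).
\]
In particular, Quillen's localization sequence breaks into short exact
sequences
\[
0\to K_{j}(\aA_{k+1})\to K_{j}(\aA_{k})\to K_{j}(\aA_{k}/\aA_{k+1})\to0.
\]

Additivity, applied to the exact sequence
\[
0\to\sigma^{a_{k}}E_{*}/I_{k}\xrightarrow{\ v_{k}\ }E_{*}/I_{k}\to
E_{*}/I_{k+1}\to0,
\]
shows that $\iota_{k+1}$ followed by the map to $K_{j}(\aA_{k})$ is
$\iota_{k}\circ(1-\sigma^{a_{k}})$. By downward induction on $k$, we may
assume that $\iota_{k+1}$ induces an isomorphism
$R_{j}/f_{k+1}\cong K_{j}(\aA_{k+1})$. Then $\iota_{k}$ vanishes on
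$f_{k}R_{j}$, and we obtain a map from the exact sequence
\[
0\to R_{j}/f_{k+1}\xrightarrow{1-\sigma^{a_{k}}}R_{j}/f_{k}\to
R_{j}/(1-\sigma^{a_{k}})\to0
\]
to the localization sequence. It is an isomorphism on both ends, and hence in
the middle.
\end{proof}

\section{An Example}\label{secexample}

Let $E_{3}$ be the Lubin--Tate theory of a height $3$ formal group over a
finite field $F$ of characteristic $p$. Its coefficient ring in degree zero is
$A=W(F)[[u_{1},u_{2}]]$, with maximal ideal $\fm$. The compact $K(3)$-local
$E_{3}$-modules are the perfect modules with $\fm$-power torsion homotopy.
Here the even modules have period $2$ and their homotopy groups have
$\Ext$-dimension $3$, so the inequality in Definition~\ref{defheart} fails.
The conclusion about $K_{0}$ fails with it, although graded finite length
$\pi_{*}E_{3}$-modules have just one simple object up to shift.

\begin{prop}
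At every prime, the Grothendieck group of the category of compact $K(3)$-local
$E_{3}$-modules is not finitely generated.
\end{prop}

\begin{proof}
We use nonconnective $K$-theory, and write $K_{\fm}$ for $K$-theory with
support in $\fm$. Let $e=\tau_{\geq0}E_{3}$. By localization, $K_{\fm}(e)$ is
the total fiber of the $3$-cube formed by the $K$-theory of the rings obtained
from $e$ by inverting subsets of $\{p,u_{1},u_{2}\}$, and likewise for
$K_{\fm}(A)$. For each such ring $e'$, the fiber of $K(e')\to K(\pi_{0}e')$ is
$3$-connective, with $\pi_{3}$ naturally isomorphic to $\pi_{2}e'$
\cite[1.2]{Wal78}. So the fiber of $K_{\fm}(e)\to K_{\fm}(A)$ is connective,
and its $\pi_{0}$ is the local cohomology group
$H^{3}_{\fm}(\pi_{2}e)\cong H^{3}_{\fm}(A)$. Since $K_{\fm}(A)\simeq K(F)$, we
get an exact sequence
\[
F^{\times}\to H^{3}_{\fm}(A)\to\pi_{0}K_{\fm}(e).
\]

The perfect $e$-modules supported in $\fm$ that vanish after base change to
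$E_{3}$ are those with finite total homotopy. By d\'evissage their
Grothendieck group is $\bZ$, so $\pi_{0}K_{\fm}(e)\to\pi_{0}K_{\fm}(E_{3})$
has cyclic kernel. The map $H^{3}_{\fm}(A)\to\pi_{0}K_{\fm}(E_{3})$ therefore
has finitely generated kernel, and $H^{3}_{\fm}(A)$ is not a finitely
generated group.
\end{proof}

\end{document}
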